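# Minimax testing of separability of high-dimensional quantum states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We are given $n$ copies of an unknown quantum state on $\mathbb C^d\otimes\mathbb C^d$ and must decide whether it is separable or at trace-norm distance at least $\varepsilon$ from every separable state. Earlier work placed the required number of copies between $d^2/\varepsilon^2$ and the cost $d^4/\varepsilon^2$ of full tomography. We show that it is of order $\min(d^3/\varepsilon^4,\,d^4/\varepsilon^2)$, with no logarithmic factors, for all $d\ge2$ and all $\varepsilon$ below an absolute constant. The upper bound adapts the isometry-free analysis of Schatten-penalized estimators due to Rohde and Tsybakov (2011), with product states in the role of rank-one matrices. The lower bound compares positive and signed mixtures of random product states. We also obtain an estimator and a membership test for the convex hull of an arbitrary finite family of states.

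## 1. Introduction

Let $\rho$ be an unknown *state* on $\mathbb C^N$, that is, a positive semidefinite $N\times N$ matrix of trace one. A *measurement* on $n$ copies is a finite family of positive semidefinite operators $E_z$ on $(\mathbb C^N)^{\otimes n}$ with $\sum_zE_z=I$. The statistician chooses the measurement and observes an outcome with distribution

$$\mathbb P_\rho(z)=\operatorname{tr}(E_z\rho^{\otimes n}).\tag{1.1}$$

This model includes randomized and adaptive procedures, as well as those that first pass each copy through a quantum channel.

An *$\varepsilon$-test* for a class of states $\mathcal K$ is a measurement that accepts every $\rho\in\mathcal K$, and rejects every $\rho$ with $\inf_{\varsigma\in\mathcal K}\|\rho-\varsigma\|_{S_1}\ge\varepsilon$, in both cases with probability at least $2/3$. Here $\|\cdot\|_{S_1}$ is the trace norm. Our main example has $N=d^2$ and is the class of *separable*, or unentangled, states

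$$\mathrm{Sep}_d=\operatorname{conv}\{xx^*\otimes yy^*:\ x,y\in\mathbb C^d,\ |x|_2=|y|_2=1\}.$$

Denote by $n^*(d,\varepsilon)$ the smallest $n$ for which $\mathrm{Sep}_d$ has an $\varepsilon$-test. This is the statistical cost of detecting entanglement in a state about which nothing is known.

The complexity of separability testing is among the open questions in the survey of Montanaro and de Wolf (2016). Estimating the whole matrix gives $n^*\le Cd^4/\varepsilon^2$ [O'Donnell and Wright (2016)]. Bădescu and O'Donnell (2020) proved that $n^*\ge cd^2/\varepsilon^2$ for $\varepsilon\ge Cd^{-1/2}$ and left the gap open. To our knowledge, these are the best previous bounds. Our results are as follows.

(a) We prove that $n^*(d,\varepsilon)\le Cd^3/\varepsilon^4$. At fixed accuracy, entanglement can therefore be detected with a factor of order $d$ fewer copies than tomography requires.

(b) We prove the matching lower bound. For an absolute constant $\varepsilon_0>0$, all $d\ge2$ and all $0<\varepsilon\le\varepsilon_0$,

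$$c\min\Big(\frac{d^3}{\varepsilon^4},\frac{d^4}{\varepsilon^2}\Big)\le n^*(d,\varepsilon)\le C\min\Big(\frac{d^3}{\varepsilon^4},\frac{d^4}{\varepsilon^2}\Big).\tag{1.2}$$

In particular, testing is as hard as tomography when $\varepsilon\le d^{-1/2}$.

(c) We show that the convex hull of any $M$ known states on $\mathbb C^N$ has an $\varepsilon$-test using $CN(\log M)/\varepsilon^4$ copies.

The tests use collective measurements, and we make no claim of computational efficiency.

The guiding idea comes from trace regression. Rohde and Tsybakov (2011) showed that a Schatten-norm constraint yields a risk bound without any restricted isometry assumption. The stochastic term is split into a small multiple of a quadratic term and a remainder, called the effective noise level. The remainder is governed by an entropy that is linear, rather than quadratic, in the size of the matrices. For $d\times d$ matrices of rank at most $r$ in a Schatten-1 ball of radius $\Delta$, their rate for the squared error is $\min(rd/n,\ \Delta\sqrt{d/n},\ \Delta^2)$.

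Product states also have entropy of order $d$. In the norm natural for (1.1) they have length $\Delta=d$, and about $r=d^3$ of them exhaust the $d^4$ parameters. Equating this rate to $\varepsilon^2$ suggests (1.2).

Two obstacles stand between this analogy and a proof. First, the observables attached to different product states do not commute, so there is no noise vector whose supremum over product states could be bounded. We use an information inequality instead. Second, the noise variance depends on $\rho$. We remove this dependence by a self-bounding recursion, in the spirit of the argument that Rohde and Tsybakov adapted from Guédon and Litvak (2000) to bound entropy numbers.

Several other ingredients have precedents:

- Estimation in a $\chi^2$-norm followed by an identity test is the scheme of Acharya, Daskalakis and Kamath (2015); see Flammia and O'Donnell (2024) for a quantum application. Our identity test is that of Bădescu, O'Donnell and Wright (2019).
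- Bounding a risk by an increment of mutual information follows Yang and Barron (1999).
- Harrow and Winter (2012) combined the minimax theorem with a "pretty good" measurement. We use the logarithmic variant of that measurement [cf. Beigi and Tomamichel (2024)]. Inequality (6.2) is a form of the recoverability inequalities of Fawzi and Renner (2015) and Sutter, Berta and Tomamichel (2017).
- Moment matching in lower bounds goes back at least to Lepski, Nemirovski and Spokoiny (1999). Blanchard, Carpentier and Gutzeit (2018) applied it to convex hypotheses.

Section 2 collects notation and quoted results. Section 3 turns a basic inequality into an estimator, and Section 4 derives the tests. Section 5 contains the lower bound. The basic inequality is proved in Section 6 and the other lemmas in Section 7. Section 8 gives the entropy bound for separable states.

## 2. Preliminaries

### 2.1. Notation and elementary facts

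We write $\|\cdot\|_{S_p}$ for the Schatten norms and $\preceq$ for the semidefinite order. The letters $c,C$, with or without indices, denote positive absolute constants.

Set $D_k=\binom{d+k-1}{k}$. This sequence is nondecreasing, and $D_k\ge d^k/k!$. If $x$ is uniform on the unit sphere of $\mathbb C^d$, then $\mathbb E(xx^*)^{\otimes k}=\Pi_k/D_k$, where $\Pi_k$ is the projector of rank $D_k$ onto the symmetric tensors. Hence, for independent uniform $x,y$ and any unit $z\in\mathbb C^d\otimes\mathbb C^d$,

$$\mathbb E|\langle z,x\otimes y\rangle|^{2k}\le D_k^{-2},\qquad \big\|\mathbb E(xx^*\otimes yy^*)^{\otimes k}\big\|_{S_2}^2=D_k^{-2}.\tag{2.1}$$

The first relation is an equality for $k=1$.

### 2.2. Weighted norms and mixture classes

For a positive definite state $\sigma$ and Hermitian $X,Y$, put

$$\Lambda_\sigma(X)=2\int_0^\infty e^{-s\sigma}Xe^{-s\sigma}\,ds,\qquad \langle X,Y\rangle_\sigma=\operatorname{tr}\big(X\Lambda_\sigma(Y)\big),\qquad\|X\|_\sigma^2=\langle X,X\rangle_\sigma.$$

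The map $\Lambda_\sigma$ preserves positivity, and $O=\Lambda_\sigma(X)$ solves $\sigma O+O\sigma=2X$. In particular, $\Lambda_\sigma(I)=\sigma^{-1}$, $\Lambda_\sigma(\sigma)=I$ and $\|\sigma\|_\sigma=1$. Completing the square gives

$$\|X\|_\sigma^2=\operatorname{tr}(\sigma O^2)=\max_{W=W^*}\{2\operatorname{tr}(XW)-\operatorname{tr}(\sigma W^2)\}.$$

Consequently,

$$\|X\|_{S_1}\le\|X\|_\sigma,\qquad\text{and}\qquad \|X\|_\sigma^2\le a\|X\|_{\sigma'}^2\ \text{ if }\ \sigma'\preceq a\sigma.\tag{2.2}$$

For the first inequality, take $W=\|X\|_{S_1}\operatorname{sign}(X)$.

Let $H\ge1$. A compact set $\mathcal K$ of positive definite states is called a *mixture class of entropy $H$* if there are finitely many states $\alpha_j$ and a probability vector $(\nu_j)$ such that every $\rho\in\mathcal K$ can be written as

$$\rho=\sum_jq_\rho(j)\alpha_j,\qquad \sum_jq_\rho(j)=1,\qquad 0\le q_\rho(j)\le e^H\nu_j.\tag{2.3}$$

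### 2.3. Quoted results

We use the operator monotonicity of the logarithm and Klein's inequality

$$\operatorname{tr}\big(X(K-\log X)\big)\le\operatorname{tr}e^K-\operatorname{tr}X,\qquad X\succ0,\ K=K^*.\tag{2.4}$$

We also need the following three results.

*Lieb (1973).* For positive definite $X,Y,Z$,

$$\operatorname{tr}\exp(\log X-\log Y+\log Z)\le\int_0^\infty\operatorname{tr}\big(X(Y+sI)^{-1}Z(Y+sI)^{-1}\big)\,ds.\tag{2.5}$$

*Tikhomirov (2018), special case.* Let $X_1,\dots,X_s$ be i.i.d. centered vectors in $\mathbb R^p$ with identity covariance. Assume that $|X_1|_2^2=p$ and that $\mathbb E\langle X_1,u\rangle^6\le B$ for all unit $u$. If $s\ge2p$, then with probability at least $1-1/p$,

$$\Big\|\frac1s\sum_{i=1}^sX_iX_i^{\top}-I\Big\|_{S_\infty}\le C(B)\sqrt{p/s}.\tag{2.6}$$

*O'Donnell and Wright (2016).* In model (1.1) there is an estimator $\hat\rho$ with $\mathbb E\|\hat\rho-\rho\|_{S_1}^2\le4N^2/n$ for every state $\rho$.

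## 3. A scheme for estimating mixtures

Fix a mixture class $\mathcal K$ of entropy $H$ on $\mathbb C^N$. The quantity $\tau=NH/n$ plays the role of the effective noise level. The following basic inequality is proved in Section 6.

**Lemma 1.** *Let $\sigma\succeq I/(3N)$ be a known state, let $0<\delta\le1$ and let $n\ge1$. There is a measurement on $n$ copies with outcome $\hat\rho\in\mathcal K$ such that, for all $\rho\in\mathcal K$,*

$$\mathbb E\|\hat\rho-\rho\|_\sigma^2\le2\delta\|\rho\|_\sigma^2+7\tau\delta^{-1}.\tag{3.1}$$

No relation between $\sigma$ and $\rho$ is assumed. The price is the factor $\|\rho\|_\sigma^2$, which can be of order $N$. However, (3.1) can itself be used to find a weight for which this factor is bounded.

**Theorem 1.** *Let $0<\delta\le1$. There is a measurement on at most $CNH/\delta^2$ copies whose outcome is always a pair of states $\hat\rho\in\mathcal K$ and $\hat\sigma\succeq I/(3N)$, and which satisfies, for all $\rho\in\mathcal K$,*

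$$\mathbb E\|\hat\rho-\rho\|_{S_1}^2\le\mathbb E\|\hat\rho-\rho\|_{\hat\sigma}^2\le25\delta.$$

*Proof.* Put $\sigma_0=I/N$. For $l=0,1,\dots$, apply Lemma 1 with weight $\sigma_l$ and parameter $1/48$ to $n_l=\lceil8064H2^l\rceil$ fresh copies. Call the outcome $\hat\rho_l$ and set

$$\sigma_{l+1}=\tfrac13(\sigma_l+\hat\rho_l+I/N).$$

By (2.2) and the identity $\|\hat\rho_l\|_{\hat\rho_l}=1$,

$$\|\rho\|_{\sigma_{l+1}}^2\le2\|\hat\rho_l\|^2_{\sigma_{l+1}}+2\|\hat\rho_l-\rho\|_{\sigma_{l+1}}^2\le6+6\|\hat\rho_l-\rho\|_{\sigma_l}^2.$$

Write $R_l=\mathbb E\|\rho\|_{\sigma_l}^2$. Applying (3.1) conditionally on $\sigma_l$, we get

$$R_{l+1}\le6+\frac{R_l}4+\frac{2016NH}{n_l}\le6+\frac{R_l}4+\frac{N2^{-l}}4.$$

Since $R_0=N\operatorname{tr}\rho^2\le N$, induction gives $R_l\le8+N2^{-l}$.

Stop at $l=\lceil\log_2N\rceil$ and set $\hat\sigma=\sigma_l$. Then $\mathbb E\|\rho\|^2_{\hat\sigma}\le9$, and at most $CNH$ copies have been used. A last application of Lemma 1, with weight $\hat\sigma$, parameter $\delta$ and $\lceil NH/\delta^2\rceil$ copies, has risk at most $18\delta+7\delta$. The trace-norm bound follows from (2.2). $\square$

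## 4. Upper bounds for testing

The advantage of the weighted norm is that closeness in it can be verified cheaply. The next lemma is due in substance to Bădescu, O'Donnell and Wright (2019). We prove it in Section 7 for completeness.

**Lemma 2.** *Let $\sigma\succeq I/L$ be a known state and let $0<r\le1$. With $CL/r^2$ copies of an arbitrary state $\rho$, one can distinguish $\|\rho-\sigma\|_\sigma\le r/2$ from $\|\rho-\sigma\|_\sigma\ge r$ with error probability at most $1/6$.*

**Theorem 2.** *For $0<\varepsilon\le1$, every mixture class of entropy $H$ on $\mathbb C^N$ has an $\varepsilon$-test using at most $CNH/\varepsilon^4$ copies.*

*Proof.* Run the measurement of Theorem 1 with $\delta=\varepsilon^2/1200$, and put

$$\bar\sigma=\tfrac12(\hat\rho+\hat\sigma),\qquad\bar\rho=\tfrac12(\rho+\hat\sigma),\qquad\chi=\|\bar\rho-\bar\sigma\|_{\bar\sigma}.$$

The state $\bar\sigma$ is known and satisfies $\bar\sigma\succeq I/(6N)$. A copy of $\bar\rho$ is obtained by replacing a fresh copy of $\rho$ by $\hat\sigma$ with probability $1/2$. By (2.2),

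$$\tfrac14\|\hat\rho-\rho\|_{S_1}^2\le\chi^2\le\tfrac12\|\hat\rho-\rho\|_{\hat\sigma}^2.$$

If $\rho$ is $\varepsilon$-far from $\mathcal K$, then $\chi\ge\varepsilon/2$ surely, because $\hat\rho\in\mathcal K$. If $\rho\in\mathcal K$, Markov's inequality gives $\mathbb P(\chi>\varepsilon/4)\le200\delta/\varepsilon^2=1/6$. Now apply Lemma 2 to $\bar\rho$ and $\bar\sigma$ with $r=\varepsilon/2$. $\square$

**Corollary 1 (Separability).** *For all $d\ge2$ and $0<\varepsilon\le1$,*

$$n^*(d,\varepsilon)\le C\min(d^3/\varepsilon^4,\ d^4/\varepsilon^2).$$

*Proof.* Consider the depolarizing channel $\mathcal D(X)=\frac12X+\frac1{2d}\operatorname{tr}(X)I$ on $d\times d$ matrices. By Proposition 1 in Section 8, $\mathcal K=\mathcal D^{\otimes2}(\mathrm{Sep}_d)$ is a mixture class of entropy $3d$.

We have $\mathcal D^{-1}(X)=2X-\operatorname{tr}(X)I/d$. Hence the inverse of $\mathcal D^{\otimes2}$ is a linear combination of channels whose coefficients have absolute sum 9. It follows that a state $\varepsilon$-far from $\mathrm{Sep}_d$ is mapped to a state $(\varepsilon/9)$-far from $\mathcal K$. Applying Theorem 2 to the depolarized copies gives the first bound.

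For the second bound, use the estimator of O'Donnell and Wright and accept when it lies at distance less than $\varepsilon/2$ from $\mathrm{Sep}_d$. $\square$

**Corollary 2 (Convex hulls).** *For $0<\varepsilon\le1$, the convex hull of $M\ge3$ known states on $\mathbb C^N$ has an $\varepsilon$-test using $CN(\log M)/\varepsilon^4$ copies.*

*Proof.* The channel $\rho\mapsto(\rho+I/N)/2$ halves all distances. It maps the hull onto a mixture class of entropy $\log M$, with uniform $\nu$. Apply Theorem 2. $\square$

## 5. Minimax lower bound

**Theorem 3.** *There are absolute constants $c,\varepsilon_0>0$ such that, for all $d\ge2$ and $0<\varepsilon\le\varepsilon_0$,*

$$n^*(d,\varepsilon)\ge c\min(d^3/\varepsilon^4,\ d^4/\varepsilon^2).$$

We construct the hypotheses in local dimension $2d$, with each party holding $\mathbb C^d\otimes\mathbb C^2$. We keep the notation $N=d^2$ and order the tensor factors as $(\mathbb C^d\otimes\mathbb C^d)\otimes(\mathbb C^2\otimes\mathbb C^2)$.

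Let $F$ be the swap operator on $\mathbb C^2\otimes\mathbb C^2$, and let

$$\beta=(2I-F)/6=\mathbb E\big[uu^*\otimes(I-uu^*)\big],$$

where $u$ is uniform on the unit sphere of $\mathbb C^2$. This Werner state is separable. It satisfies $\beta\succeq I/6$ and $\operatorname{tr}(F\beta)=0$.

Let $x_1,y_1,\dots,x_m,y_m$ be independent uniform unit vectors in $\mathbb C^d$. For weights $w_1,\dots,w_m$ and $0<t\le1/4$, define

$$P_i=x_ix_i^*\otimes y_iy_i^*,\qquad\Delta_i=P_i-\frac IN,\qquad Y=\frac IN+\frac1m\sum_{i=1}^mw_i\Delta_i,$$

$$\rho=(1-t)\,\frac IN\otimes\beta+t\,Y\otimes\frac{I_4}4.\tag{5.1}$$

If all $w_i\in[0,1]$, then $Y\in\mathrm{Sep}_d$, and so $\rho\in\mathrm{Sep}_{2d}$.

The weights are drawn independently of each other and of the vectors, from one of the two laws

$$\mu_0=\frac1{32}\sum_{l=1,3,5}\binom6l\delta_{(l-1)/5},\qquad\mu_1=\frac1{32}\sum_{l=0,2,4,6}\binom6l\delta_{(l-1)/5}.$$

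Their moments agree up to order five, since $\mu_1-\mu_0$ is a multiple of a sixth finite difference. The law $\mu_0$ is supported in $[0,1]$, whereas $\mu_1$ puts mass $1/32$ at $-1/5$.

For $0\le h\le m$, let $\rho_h$ be the matrix (5.1) with $w_i\sim\mu_1$ for $i\le h$ and $w_i\sim\mu_0$ for $i>h$. Set

$$\mathcal A_h=\Big\{\sum_{i\le h}P_i\preceq\frac{2m}NI\Big\},\qquad\Omega_h=\mathbb E\big[\rho_h^{\otimes n}\mathbf 1_{\mathcal A_h}\big].$$

The first of the next two lemmas says that $\rho_m$ is far from separable. The second says that it is hard to distinguish from $\rho_0$.

**Lemma 3.** *There are absolute constants $d_0$, $C_0\ge1$, $0<c_0\le1/100$ and $c_1>0$ with the following property. Let $d\ge d_0$ and $C_0d^2\le m\le c_0d^3$. With probability at least $9/10$, the event $\mathcal A_m$ holds and there is a Hermitian $W$ such that*

$$\|W\|_{S_\infty}\le1,\qquad\operatorname{tr}(W\varsigma)\ge0\ \ \text{for all }\varsigma\in\mathrm{Sep}_{2d},\qquad\operatorname{tr}(W\rho_m)\le-c_1td/\sqrt m.$$

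**Lemma 4.** *Let $m\ge N$. Then $\rho_h$ is a state on the event $\mathcal A_h$. If moreover $n\le m^2/(6dt^2)$, then*

$$\|\Omega_m-\Omega_0\|_{S_1}\le10m/d^3+\mathbb P(\mathcal A_m^c).$$

*Proof of Theorem 3.* Let $d\ge\max(d_0,2C_0/c_0)$, and choose

$$m=\Big\lfloor\min\Big(c_0d^3,\frac{c_1^2d^2}{16\varepsilon^2}\Big)\Big\rfloor,\qquad t=\frac{\varepsilon\sqrt m}{c_1d}\le\frac14.$$

If $\varepsilon_0$ is small enough, then $m\ge C_0d^2$. By Lemma 3 and trace duality, $\rho_m$ is a state $\varepsilon$-far from $\mathrm{Sep}_{2d}$ with probability at least $9/10$.

Let $E$ be the accepting operator of an $\varepsilon$-test on $n$ copies. Then $\operatorname{tr}(E\Omega_0)\ge2/3$ and $\operatorname{tr}(E\Omega_m)\le1/3+1/10$. If $n\le m^2/(6dt^2)$, Lemma 4 gives $\|\Omega_m-\Omega_0\|_{S_1}\le1/5$, a contradiction. Therefore

$$n^*(2d,\varepsilon)>\frac{m^2}{6dt^2}=\frac{c_1^2md}{6\varepsilon^2}\ge c\min\Big(\frac{d^4}{\varepsilon^2},\frac{d^3}{\varepsilon^4}\Big).$$

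The same bound holds in local dimension $2d+1$. Indeed, we can pad the states and $W$ with zeros, which keeps $W$ nonnegative on product vectors.

For the remaining bounded values of the dimension, it suffices to prove $n^*\ge c/\varepsilon^2$ with two qubits. Let $\Pi_\pm=(I\pm F)/2$ and

$$\beta_s=\frac{1-s}2\cdot\frac{\Pi_+}3+\frac{1+s}2\,\Pi_-.$$

Then $\beta_0=\beta$ is separable. The state $\beta_\varepsilon$ is $\varepsilon$-far from separable, also after padding, because $F$ is nonnegative on product vectors and $\operatorname{tr}(F\beta_\varepsilon)=-\varepsilon$. A copy of $\beta_s$ can be prepared from one toss of a coin with success probability $(1+s)/2$. Distinguishing $s=0$ from $s=\varepsilon$ requires $c/\varepsilon^2$ tosses. $\square$

Corollary 1 and Theorem 3 together prove (1.2).

**Remark 1.** The auxiliary qubits serve the range $\varepsilon\ll d^{-1/2}$. They place the base point $(I/N)\otimes\beta$ on the boundary of the separable set while keeping all its eigenvalues of order $1/N$. Arbitrarily small perturbations can then be entangled, although their statistical effect is only quadratic in $t$.

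## 6. Control of the stochastic term

This section proves Lemma 1. We first bound the Bayes risk under an arbitrary prior $\pi$ on a finite set $\Theta\subset\mathcal K$, and then apply the minimax theorem.

*An increment of information.* With $q_\rho$ as in (2.3), put

$$\omega_j^{(k)}=\sum_{\rho\in\Theta}\pi(\rho)q_\rho(j)\rho^{\otimes k},\qquad\omega^{(k)}=\sum_j\omega_j^{(k)},\qquad p_j=\operatorname{tr}\omega_j^{(k)}.$$

The numbers $p_j$ do not depend on $k$. Discard the indices with $p_j=0$, so that all these matrices are positive definite. Define

$$h_k=\sum_j\operatorname{tr}\big[\omega_j^{(k)}(\log\omega_j^{(k)}-\log\omega^{(k)})\big].$$

By (2.3), $\omega_j^{(n)}\preceq e^H\nu_j\omega^{(n)}$. Monotonicity of the logarithm yields

$$h_n\le H+\sum_jp_j\log\nu_j\le H+\sum_jp_j\log p_j=H+h_0.$$

We can therefore fix $0\le k<n$ such that

$$h_{k+1}-h_k\le H/n.\tag{6.1}$$

*The measurement.* The map

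$$\mathcal T(X)=\int_0^\infty(\omega^{(k)}+sI)^{-1}X(\omega^{(k)}+sI)^{-1}\,ds$$

preserves positivity, is self-adjoint for the trace pairing, and sends $\omega^{(k)}$ to $I$. Hence the operators $E_{\rho'}=\pi(\rho')\mathcal T(\rho'^{\otimes k})$, $\rho'\in\Theta$, form a measurement on the first $k$ copies.

If $\rho\sim\pi$ and $\rho'$ is the outcome, their joint law is

$$\mathbb P(\rho,\rho')=\pi(\rho)\pi(\rho')\operatorname{tr}\big[\rho^{\otimes k}\mathcal T(\rho'^{\otimes k})\big].$$

This law is symmetric, so $\rho'$ also has distribution $\pi$.

*An exponential inequality.* Let $W_j$ be Hermitian $N\times N$ matrices, and set

$$K_j=\log\omega^{(k+1)}-\log(\omega^{(k)}\otimes I)+\log(\omega_j^{(k)}\otimes e^{W_j}).$$

The last term equals $\log\omega_j^{(k)}\otimes I+I\otimes W_j$. Also, the partial trace of $\omega_j^{(k+1)}$ over the last copy is $\omega_j^{(k)}$. Applying (2.4) with $X=\omega_j^{(k+1)}$ and $K=K_j$, and summing over $j$, we get

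$$\mathbb E\sum_jq_\rho(j)\operatorname{tr}(\rho W_j)-(h_{k+1}-h_k)\le\sum_j\operatorname{tr}e^{K_j}-1.$$

By (2.5),

$$\operatorname{tr}e^{K_j}\le\operatorname{tr}\big[\omega^{(k+1)}\big(\mathcal T(\omega_j^{(k)})\otimes e^{W_j}\big)\big].$$

Since $\mathcal T(\omega_j^{(k)})=\sum_{\rho'}q_{\rho'}(j)E_{\rho'}$, these bounds and (6.1) give

$$\mathbb E\sum_jq_\rho(j)\operatorname{tr}(\rho W_j)\le\frac Hn+\mathbb E\sum_jq_{\rho'}(j)\operatorname{tr}\big[\rho(e^{W_j}-I)\big].\tag{6.2}$$

*Decoupling.* Choose $W_j=\frac{\delta}{3N}\Lambda_\sigma(\alpha_j)$. We have

$$0\preceq\Lambda_\sigma(\alpha_j)\preceq\Lambda_\sigma(I)=\sigma^{-1}\preceq3NI.$$

Thus $0\preceq W_j\preceq\delta I$, which implies $e^{W_j}-I\preceq(1+\delta)W_j$. By (2.3), inequality (6.2) now gives

$$\mathbb E\|\rho\|_\sigma^2\le3\tau\delta^{-1}+(1+\delta)\,\mathbb E\langle\rho,\rho'\rangle_\sigma.$$

Since $\rho$ and $\rho'$ have the same law, $\mathbb E\langle\rho,\rho'\rangle_\sigma\le\mathbb E\|\rho\|_\sigma^2$ by the Cauchy–Schwarz inequality. Therefore

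$$\mathbb E\|\rho'-\rho\|_\sigma^2=2\mathbb E\|\rho\|_\sigma^2-2\mathbb E\langle\rho,\rho'\rangle_\sigma\le2\delta\,\mathbb E\|\rho\|_\sigma^2+6\tau\delta^{-1}.\tag{6.3}$$

*Removing the prior.* For a measurement $E$ on $n$ copies with outcomes in $\Theta$, put

$$R(\rho,E)=\sum_{\rho'\in\Theta}\operatorname{tr}(E_{\rho'}\rho^{\otimes n})\|\rho'-\rho\|_\sigma^2-2\delta\|\rho\|_\sigma^2.$$

These measurements form a compact convex set, and $R$ is affine in $E$. By (6.3) and the minimax theorem, a single $E$ satisfies $R(\rho,E)\le6\tau/\delta$ for all $\rho\in\Theta$.

Finally, $\|\rho^{\otimes n}-\tilde\rho^{\otimes n}\|_{S_1}\le n\|\rho-\tilde\rho\|_{S_1}$. Hence $R(\cdot,E)$ is Lipschitz on $\mathcal K$, with a constant that depends on neither $E$ nor $\Theta$. Taking for $\Theta$ a sufficiently fine net of $\mathcal K$ gives (3.1). $\square$

## 7. Proofs of the remaining lemmas

*Proof of Lemma 2.* Work in an eigenbasis of $\sigma$, with eigenvalues $s_i$ and matrix units $e_{ij}$. Define the Hermitian operators

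$$G=\sum_{i,j}\frac2{s_i+s_j}\,e_{ij}\otimes e_{ji},\qquad U=\binom n2^{-1}\sum_{a<b}G_{ab},$$

where $G_{ab}$ acts on copies $a$ and $b$. We measure $U$ in its eigenbasis.

Put $\chi=\|\rho-\sigma\|_\sigma$ and $O=\Lambda_\sigma(\rho-\sigma)$. The outcome has mean $\operatorname{tr}(G\rho^{\otimes2})=\|\rho\|_\sigma^2=1+\chi^2$. To bound its variance, we consider three kinds of terms.

Disjoint pairs are uncorrelated. A pair repeated twice contributes at most $\|G\|_{S_\infty}^2\le L^2$. For two pairs with one common index,

$$\operatorname{tr}(G_{12}G_{13}\rho^{\otimes3})=\operatorname{tr}[\rho(I+O)^2].$$

Their covariance is thus the variance of $O$ in the state $\rho$, which is at most

$$\operatorname{tr}(\rho O^2)=\operatorname{tr}[\sigma(O^2+O^3)]\le\chi^2+\sqrt L\chi^3.$$

Here we used $\|O\|_{S_\infty}^2\le L\operatorname{tr}(\sigma O^2)=L\chi^2$. Counting the pairs, we obtain

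$$\operatorname{Var}(U)\le\frac4n(\chi^2+\sqrt L\chi^3)+\frac{4L^2}{n^2}.$$

For $n\ge CL/r^2$ with $C\ge2$, this is at most $12\max(\chi,r)^4/C$. Under either hypothesis, the mean lies on the appropriate side of $1+r^2/2$, at distance at least $\max(\chi,r)^2/4$. Chebyshev's inequality completes the proof. $\square$

*Proof of Lemma 3.* Let $S=\{i:w_i<0\}$, $\gamma=1/500$ and

$$B=\gamma I+\sum_{i\in S}\Delta_i.$$

We show that a multiple of $B\otimes F$ has the required properties. Each exceptional event below has probability tending to zero as $d\to\infty$, uniformly in the admissible $m$. First, $|S|\ge m/40$ outside such an event. We condition on weights with this property.

*Step 1: operator norm.* View $\sqrt{2N}\,x_i\otimes y_i$ as a vector in $\mathbb R^{2N}$. By phase invariance and (2.1), it is centered with identity covariance, and its marginals have sixth moments at most $(2N)^3D_3^{-2}\le288$. We also have

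$$|\langle z,v\rangle|^2=(\operatorname{Re}\langle z,v\rangle)^2+(\operatorname{Re}\langle\mathrm iz,v\rangle)^2.$$

If $C_0\ge160$, we may therefore apply (2.6) to the samples indexed by $S$ and by $\{1,\dots,m\}$. With probability at least $1-1/N$,

$$\Big\|\sum_{i\in S}\Delta_i\Big\|_{S_\infty}\le C_1\sqrt{m/N},\qquad\Big\|\sum_{i\le m}\Delta_i\Big\|_{S_\infty}\le C_1\sqrt{m/N}.$$

The second bound implies $\mathcal A_m$ if $C_0\ge C_1^2$. The first gives

$$\|B\otimes F\|_{S_\infty}\le(C_1+1)\sqrt m/d.\tag{7.1}$$

*Step 2: value at $\rho_m$.* Since $\operatorname{tr}(F\beta)=0$ and $\operatorname{tr}F=2$, we have $\operatorname{tr}[(B\otimes F)\rho_m]=\frac t2\operatorname{tr}(BY)$. Moreover,

$$\operatorname{tr}(BY)=\gamma-\frac{|S|}{5m}\Big(1-\frac1N\Big)+\frac1m\sum_{i\in S}\sum_{j\ne i}w_j\operatorname{tr}(\Delta_i\Delta_j).$$

The variables $\operatorname{tr}(\Delta_i\Delta_j)$, $i<j$, are centered and uncorrelated. By (2.1), each has variance at most $4/d^4$. The last term above thus has variance at most $8/d^4$. Outside an exceptional event, $\operatorname{tr}(BY)\le\gamma-1/250=-\gamma$, so that

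$$\operatorname{tr}[(B\otimes F)\rho_m]\le-\gamma t/2.\tag{7.2}$$

*Step 3: nonnegativity on product vectors.* Let the two parties hold $\phi=\sum_{a=1}^2\phi_a\otimes e_a$ and $\psi=\sum_{a=1}^2\psi_a\otimes e_a$. Put $Z=\sum_a\phi_a\psi_a^*$. For $d\times d$ matrices $P,Q$, the quadratic form of $(P\otimes Q)\otimes F$ at $\phi\otimes\psi$ equals

$$\sum_{a,b}(\phi_a^*P\phi_b)(\psi_b^*Q\psi_a)=\operatorname{tr}(PZQZ^*).$$

The quadratic form of $B\otimes F$ is therefore $\gamma\|Z\|_{S_2}^2+\Phi(Z)$, where

$$\Phi(Z)=\sum_{i\in S}\big(|x_i^*Zy_i|^2-\|Z\|_{S_2}^2/N\big).$$

It suffices to show that

$$\Phi(Z)\ge-\gamma\quad\text{whenever }\operatorname{rank}(Z)\le2\text{ and }\|Z\|_{S_2}=1.\tag{7.3}$$

Fix any $Z$ with $\|Z\|_{S_2}=1$ and let $\xi=|x_1^*Zy_1|^2$. By (2.1), $\mathbb E\xi=1/N$ and $\mathbb E\xi^k\le D_k^{-2}$. Since $\xi\ge0$, we have $\mathbb Ee^{-\lambda(\xi-1/N)}\le e^{2\lambda^2/d^4}$ for all $\lambda\ge0$. Hence

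$$\mathbb P(\Phi(Z)\le-u)\le\exp\big(-u^2d^4/(8m)\big).\tag{7.4}$$

In the other direction,

$$\mathbb Ee^{d\xi/2}\le1+\frac d{2N}+\sum_{k\ge2}2^{-k}D_k^{-1}\le\exp\Big(\frac d{2N}+\frac1{d^2}\Big).$$

As $m\le d^3$, the last two bounds imply

$$\mathbb P(|\Phi(Z)|\ge50)\le2e^{-24d}.\tag{7.5}$$

Write $\Phi(Z,Z')$ for the Hermitian form associated with $\Phi$. Let $M$ be the supremum of $|\Phi(ab^*,a'b'^*)|$ over unit vectors $a,b,a',b'$. The unit sphere of $\mathbb C^d$ has a $1/8$-net with at most $17^{2d}$ points. By multilinearity, $M$ is at most twice the maximum over this net. For $Z,Z'$ of unit $S_2$-norm, polarization gives

$$|\Phi(Z,Z')|\le\frac14\sum_{l=0}^3|\Phi(Z+\mathrm i^lZ')|,\qquad\text{where }\sum_{l=0}^3\|Z+\mathrm i^lZ'\|_{S_2}^2=8.$$

By (7.5) and the union bound, $M\le200$ except with probability $8\cdot17^{8d}e^{-24d}\le8e^{-d}$. On this event, the singular value decomposition yields

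$$|\Phi(Z,Z')|\le200\|Z\|_{S_1}\|Z'\|_{S_1}\quad\text{for all }Z,Z'.\tag{7.6}$$

Now let $\eta=\gamma/6400$ and take an $\eta$-net of the unit ball of $\mathbb C^d$ with at most $(3/\eta)^{2d}$ points. A matrix $Z$ as in (7.3) has the form $a_1b_1^*+a_2b_2^*$, with all four vectors in the unit ball. Replacing them by net points gives a matrix $Z_0$ with $\|Z-Z_0\|_{S_1}\le4\eta$. Both $Z$ and $Z_0$ have $S_1$-norm at most 2, so (7.6) gives

$$|\Phi(Z)-\Phi(Z_0)|\le3200\eta=\gamma/2.$$

By (7.4), every such $Z_0$ satisfies $\Phi(Z_0)\ge-\frac\gamma8\|Z_0\|_{S_2}^2\ge-\gamma/2$, except with probability

$$(3/\eta)^{8d}\exp\big(-\gamma^2d^4/(512m)\big).$$

This is at most $e^{-d}$ if $c_0$ is small enough. This proves (7.3).

In view of (7.1) and (7.2), the lemma holds with $W=d\,(B\otimes F)/((C_1+1)\sqrt m)$ and $c_1=\gamma/(2C_1+2)$. $\square$

*Proof of Lemma 4.* Fix $1\le h\le m$. On $\mathcal A_{h-1}$ we have $\sum_{i\le h}P_i\preceq(3m/N)I$, whatever the value of $P_h$. Suppose that $w_i\in[-1/5,1]$ for $i\le h$ and $w_i\in[0,1]$ for $i>h$. Then

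$$Y\succeq-\frac1{5m}\sum_{i\le h}P_i\succeq-\frac3{5N}I.$$

Since $t\le1/4$, the matrix (5.1) satisfies

$$\rho\succeq\frac1N\Big(\frac{1-t}6-\frac{3t}{20}\Big)I\succeq\frac I{12N}.\tag{7.7}$$

Its trace is one, so it is a state. As $\mathcal A_h\subset\mathcal A_{h-1}$, the first assertion follows.

Next write

$$\Omega_h-\Omega_{h-1}=\mathbb E\big[(\rho_h^{\otimes n}-\rho_{h-1}^{\otimes n})\mathbf 1_{\mathcal A_{h-1}}\big]-\mathbb E\big[\rho_h^{\otimes n}\mathbf 1_{\mathcal A_{h-1}\setminus\mathcal A_h}\big].$$

By (7.7), the trace norms of the second terms sum over $h$ to $\mathbb P(\mathcal A_m^c)$. It remains to bound the trace norm of each first term by $10/d^3$.

Couple $\rho_h$ and $\rho_{h-1}$ so that they differ only in $w_h$. Condition on all variables except $(w_h,x_h,y_h)$. This determines whether $\mathcal A_{h-1}$ holds, and we assume that it does. Let $\varsigma$ be the state (5.1) with $w_h=0$, and let $V=\frac tm\Delta_h\otimes\frac{I_4}4$. The conditional expectation of $\rho_h^{\otimes n}-\rho_{h-1}^{\otimes n}$ is

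$$\Gamma=\sum_{T\subset\{1,\dots,n\}}a_{|T|}\,\mathbb E[V^{\otimes T}]\otimes\varsigma^{\otimes T^c},\qquad a_k=\int w^k\,d(\mu_1-\mu_0)(w).$$

Here $a_k=0$ for $k\le5$, and $|a_k|\le2$ for all $k$.

By the Cauchy–Schwarz inequality, $\|\Gamma\|_{S_1}\le\|(\varsigma^{\otimes n})^{-1/2}\Gamma\|_{S_2}$. The summands of $\Gamma$ are orthogonal for this weighted norm, because $\operatorname{tr}(V\varsigma^{-1}\varsigma)=\operatorname{tr}V=0$.

Removing the trace is an orthogonal projection in $S_2$, so (2.1) gives $\|\mathbb E\Delta_h^{\otimes k}\|_{S_2}^2\le D_k^{-2}$. Using (7.7) for $\varsigma$ and the identity $\|I_4/4\|_{S_2}^2=1/4$, we find

$$\|\Gamma\|_{S_1}^2\le4\sum_{k\ge6}\frac1{k!}\Big(\frac{3nNt^2}{m^2}\Big)^kD_k^{-2}.$$

The assumption on $n$ means that $3nNt^2/m^2\le d/2$. Since $d^k/k!\le D_k$, and $D_k\ge d^6/720$ for $k\ge6$,

$$\|\Gamma\|_{S_1}^2\le4\sum_{k\ge6}2^{-k}D_k^{-1}\le90\,d^{-6}.\qquad\square$$

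## 8. Entropy of depolarized separable states

The last ingredient is an entropy bound that is linear in $d$. Its proof uses the outcome distribution of the optimal measurement for estimating a pure state [Hayashi (1998)]. Related approximations of the state space by polytopes were studied by Aubrun and Szarek (2017).

**Proposition 1.** *The set $\mathcal D^{\otimes2}(\mathrm{Sep}_d)$ is a mixture class of entropy $3d$.*

*Proof.* The set is compact, and its elements dominate $I/(4d^2)$.

By Carathéodory's theorem, there is a finitely supported probability measure $\lambda$ on the unit sphere of $\mathbb C^d$ with

$$\int(uu^*)^{\otimes(d+1)}\,d\lambda(u)=\Pi_{d+1}/D_{d+1}.$$

For a unit vector $x$, put $f_x(u)=D_d|\langle u,x\rangle|^{2d}$. Then $0\le f_x\le4^d$.

The matrix $\int f_x(u)\,uu^*\,d\lambda(u)$ does not change if $\lambda$ is replaced by the uniform measure. It therefore has trace one and commutes with every unitary fixing $x$. Its eigenvalue at $x$ is $D_d/D_{d+1}=(d+1)/(2d)$, so all the other eigenvalues equal $1/(2d)$. Consequently,

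$$\int f_x\,d\lambda=1,\qquad\int f_x(u)\,uu^*\,d\lambda(u)=\mathcal D(xx^*).$$

Thus $\mathcal D(xx^*)\otimes\mathcal D(yy^*)$ is a mixture of the states $uu^*\otimes vv^*$, with density $f_x(u)f_y(v)\le16^d\le e^{3d}$ relative to $\nu=\lambda\otimes\lambda$. This bound on the density is preserved by convex combinations, which proves (2.3). $\square$
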